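\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[round]{natbib}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\newtheorem{exmp}{Example}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\B{\mathbb{B}}
\def\K{\mathsf{K}}
\def\A{\mathsf{A}}
\def\one{\mathbf{1}}
\def\Pd{\mathcal{P}_d}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\KL}{KL}

\title{Testing Curvature with Many Continuous Treatments at a Nearly Parametric Rate: A Sequential Design Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a test of convexity or concavity of the mean response to $d$ continuous treatments, for experiments in which doses can be assigned sequentially. The outcome only needs a bounded second moment. There is no index structure, no smoothness and no restriction on treatment effect heterogeneity. The test controls size in finite samples, and with $n$ units it detects every alternative at $L^2$ distance $(d\log n)^C/\sqrt n$ from the null, where $C$ is an absolute constant. Hence the minimax separation rate is parametric up to logarithms in every dimension, and the required sample size is polynomial in the dimension. We also show that, with two or more treatments, no design drawn before the outcomes are seen attains this rate.
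\end{abstract}

\section{Introduction}\label{intro}

This paper asks how large an experiment must be to reveal whether continuous treatments have diminishing or increasing returns. Nonparametric tests of curvature have slow rates, which deteriorate further with the number of regressors. For this reason \citet{szy} imposes a single-index transformation model and compares triples of observations with equally spaced index values. We show that an experimenter who chooses the doses can escape the curse of dimensionality without any such model.

Let $x\in\Omega=(0,1)^d$ be a vector of doses, $Y_i(x)$ the potential outcome of unit $i$, and $f(x)=\E\,Y_i(x)$ the mean response. Each unit is observed at one dose. We test
\begin{gather}\label{hyp}
H_0: f\text{ is convex}\qquad vs\qquad H_A:\ \Delta(f)\equiv\inf_{\phi\text{ convex}}\|f-\phi\|_{L^2(\Omega)}\ge\eps .
\end{gather}
Concavity is tested by changing the sign of the outcome.

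\begin{exmp}\emph{\textbf{(Returns to several inputs)}}
A firm assigns spending on $d$ advertising channels to arriving customers. If each customer's response is concave, so is $f$, however the responses differ across customers. Concavity in each channel separately does not imply joint concavity, so the test must also search over unknown combinations of channels.
\end{exmp}

\begin{exmp}\emph{\textbf{(Transformation models)}}
Let $T(Y_i(x))=x'\beta+U_i$ with $T$ increasing. If $T$ is concave, then $f(x)=\E\,T^{-1}(x'\beta+U_i)$ is convex. A rejection in \eqref{hyp} therefore refutes concavity of $T$ for any distribution of $U_i$. It keeps its meaning as a statement about the mean response when the transformation model is wrong.
\end{exmp}

Our main result is that $(2d\log(e/\eps))^C\eps^{-2}$ units suffice for \eqref{hyp}. Estimating one mean to accuracy $\eps$ already takes of order $\eps^{-2}$ units. Thus, up to a polynomial in $d$ and $\log(1/\eps)$, testing the curvature of an arbitrary response surface is no harder than comparing two treatment arms. The price is sequential assignment, and we prove that this price must be paid. If all doses are drawn in advance, from any joint distribution, the separation rate is at best $n^{-4/9}$ for $d=2$ and $n^{-1/3}$ for $d\ge5$, up to logarithms.

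For observational data, multivariate tests of curvature include \citet{aj}, \citet{sck} and \citet{fs}. Optimal rates in one dimension, which are nonparametric and require smoothness, are studied by \citet{ds} and \citet{jn}. Sequential exploration of response surfaces goes back to \citet{bw}, and \citet{jh} assess convexity sequentially on a given finite set of points. \citet{afhkr} show that a function \emph{known} to be convex can be minimised from noisy evaluations at rate $n^{-1/2}$, up to a polynomial in $d$ and $\log n$. Our result is the counterpart for checking that assumption.

The closest formulation of our problem is in the property testing literature, where evaluations are exact. The test of \citet{bry} for bounded functions on the cube needs a number of evaluations exponential in $d$. For Lipschitz functions under the Gaussian measure, \citet{pmmn} need $d^{O(1/\eps^2)}$. \citet{bbb} show that adaptivity helps on discrete grids, and \citet{cdnsw} give lower bounds for testing convex sets. Our analysis uses an inequality between global distance and local violations, in the spirit of the directed Poincar\'e inequality for monotonicity of \citet{pinto}. The tools from optimal transport and convex geometry are credited where they are used.

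Section \ref{idea} explains the procedure informally. Section \ref{formal} defines it and states the main theorem, and Section \ref{lower} gives the lower bounds. The lemmas and the proofs of both theorems are in the Appendix.

\section{Main idea}\label{idea}

Suppose that $f(u,y)=y^2+\eps h(u)$, where $h$ is not convex and the axes $(u,y)$ are unknown. A triple of doses on a line can violate convexity only by an amount of order $\eps$, and only if the line is almost parallel to the $u$ axis. Confirming one such violation takes about $\eps^{-2}$ units. We can therefore afford very few attempts, and must first find the direction in which $f$ is flat.

To do so, we draw a dose $X$ at random and repeatedly cut the cell that contains it. Each cut is made at a random position, across a direction in which the estimated gradient of $f$ varies most. In the example this is nearly the $y$ direction, so the cell becomes a thin strip along the $u$ axis. When the curvature left in the cell is comparable to $\eps$, we check three inequalities at $X$.

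Two difficulties arise in general. First, the cuts preserve only short segments along which the best convex approximation of $f$ is affine. We must show that violations on these segments account for $\Delta(f)$, without losing a power of $\eps$ or an exponential in $d$. This is Proposition \ref{prop}. Second, $X$ may lie in a tiny part of its cell whose geometry the cuts have missed. We recognise this event from the data and restart the test on a small cube around $X$. Restarts are rare, so they matter only if $f$ is much further from convex on these cubes than on $\Omega$. This makes them cheap.

\section{Formal definition and finite-sample theory}\label{formal}

\begin{assumption}\label{A1}
\begin{enumerate}[(a)]
\item The dose $X_i\in\Omega$ is chosen by the experimenter as a possibly randomised function of the earlier doses and outcomes.
\item Given the past and $X_i=x$, the outcome $Y_i$ has distribution $F_x$, where $x\mapsto F_x$ is a Borel kernel with mean $f(x)$ and $\int y^2dF_x(y)\le1$.
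\end{enumerate}
\end{assumption}

Throughout, $C$ denotes an absolute constant that may change from line to line, $B(x,r)$ is a Euclidean ball and $\B=B(0,1)$. For a set, $|\cdot|$ is its volume. We write $u_+$ and $u_-$ for the positive and negative parts, both nonnegative.

\subsection{Violations on flat segments}

A \emph{triple} consists of points $a$, $b$ and $x=(1-s)a+sb$ with $s\in[0,1]$. Its \emph{$R$-extension} is the segment $\{a+r(b-a):|r|\le R\}$, where $R\ge2$. For functions $u$ and $c\ge0$ put
\begin{align*}
V_u(a,x,b)&=u(x)-(1-s)u(a)-su(b),\\
c[a,x,b]&=c(a)+c(x)+c(b)+\int_0^1c(a+r(b-a))\,dr .
\end{align*}
The convex functions form a closed convex cone in $L^2(\Omega)$. Let $\phi$ be the projection of $f$ on this cone and $g=f-\phi$, so that $\|g\|_2=\Delta(f)$.

\begin{proposition}\label{prop}
Let $f$ be Borel with $|f|\le1$ and $\Delta=\Delta(f)>0$. Then $|\phi|\le8d$. Suppose that a Borel function $c\ge0$ satisfies $V_f(a,x,b)\le c[a,x,b]$ whenever the $R$-extension of the triple lies in $\Omega$ and $\phi$ is affine on it. Then
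\begin{gather*}
\Delta\le\big(2dR\log(e/\Delta)\big)^C\,\|c\|_{L^2(\Omega)} .
\end{gather*}
\end{proposition}

\begin{proof}
By the projection property, $\int g\phi=0$ and $\int gw\le0$ for every Lipschitz convex $w$. Let $\pi_\xi$ be the conditional law of a uniform point of $\Omega$ given $\nabla\phi=\xi$, and let $L_\xi$ be the relative interior of its support. By Lemma \ref{lem:faces}, for almost every $\xi$ the measure $\pi_\xi$ is $1/d$-concave, $\phi$ is affine on $L_\xi$, and $\int gw\,d\pi_\xi\le0$ for every Lipschitz convex $w$.

In particular $g$ is orthogonal to affine functions in $L^2(\pi_\xi)$, so $\|\phi\|_{L^2(\pi_\xi)}\le1$. Lemma \ref{lem:basic}(b), applied to $\pm\phi$, gives $|\phi|\le8d$ on $L_\xi$. The bound then holds almost everywhere, and everywhere by continuity. Hence $|g|\le9d$.

On $L_\xi$ we have $V_f=V_g$. If $\|g\|_{L^2(\pi_\xi)}\ge\Delta/2$, Lemma \ref{lem:CZ} therefore gives $\|g\|_{L^2(\pi_\xi)}\le\Gamma_0\|c\|_{L^2(\pi_\xi)}$ with $\Gamma_0=(2dR\log(e/\Delta))^C$. Squaring and integrating over $\xi$ yields $\Delta^2\le\Delta^2/4+\Gamma_0^2\|c\|_2^2$.
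\end{proof}

\subsection{Local test}

Every convex body $Q\subset\R^d$ has affine \emph{John coordinates} in which $\B\subset Q\subset d\B$. All lengths, balls and derivatives inside a cell refer to these coordinates, chosen measurably.

Let $Z$ have a smooth radial density $\kappa$ that is constant on $(1-\frac1{2d})\B$ and decreases to zero at radius $1-\frac1{4d}$. Rescaling a fixed cutoff function, we may take $\kappa\ge1/|\B|$ on the smaller ball and all directional derivatives of order $j\le3$ bounded by $Cd^j/|\B|$. Put $\K_\rho u(y)=\E\,u(y+\rho Z)$, and let $\A_\rho u(x)$ be the average of $u$ over $B(x,\rho)$. For unit vectors $v$ and $0\le j\le3$,
\begin{gather}\label{kernel}
|\partial_v^j\K_\rho u(y)|\le C(d/\rho)^j\A_\rho|u|(x)\qquad\text{if }|y-x|\le\rho/(4d).
\end{gather}

Fix a large integer $C_1$ and then a large $C_0$, both absolute. Given $\eps\in(0,1]$, set
\begin{gather*}
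\Lambda=\lceil C_0d\log(e/\eps)\rceil,\qquad N=\Lambda^4,\qquad P=100dN,\qquad M=\Lambda^{C_1},\qquad p=e^{-\Lambda^2/4},\\
\rho=\frac1{2P},\qquad\rho_1=\Big(1-\frac3{4d}\Big)\rho,\qquad s_0=\frac\rho{8d^2},\qquad\sigma=M^{-6},\qquad\tau_0=\frac\eps M .
\end{gather*}
A \emph{level} is a number $\tau\in\{\tau_0,2\tau_0,4\tau_0,\dots\}$ with $\tau\le2$. There are at most $\Lambda$ levels. Constants that depend on $C_1$ are denoted by $C'$.

All the estimates we need are of linear functionals $\int f\,d\mu$ with a known signed measure $\mu$ of total variation $\|\mu\|$. We draw doses from $|\mu|/\|\mu\|$, multiply the outcomes by $\pm\|\mu\|$, and take a median of means. This gives error at most $a$ with probability at least $1-p$, using $C\Lambda^2\lceil\|\mu\|^2/a^2\rceil$ fresh units. We call it an \emph{estimate with accuracy $a$}.

For a cell $Q$ and a point $z$ with $B(z,\rho)\subset Q$, define
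\begin{align*}
T_1(z)&=\K_\sigma f(z)-f(z),\\
T_2(z)&=(1-\sigma/\rho_1)f(z)+(\sigma/\rho_1)\K_{\rho_1}f(z)-\K_\sigma f(z),\\
T_3(z)&=\lambda_{\min}\big(\nabla^2\K_\sigma f(z)\big).
\end{align*}
All three are nonnegative if $f$ is convex. The \emph{local test at level $\tau$} estimates $T_1$, $T_2$ and the entries of the Hessian with accuracy $\tau/(64d)$. It rejects if one of the resulting estimates of $T_1,T_2,T_3$ is below $-\tau/32$. If $B(z,\rho)\not\subset Q$, it accepts.

\subsection{Global test}

For each level $\tau$ we define nested random partitions $\mathcal Q_0,\dots,\mathcal Q_N$ of $\Omega$ into convex polytopes. The boxes of $\mathcal Q_0$ are cut out by the hyperplanes $\log(x_l/(1-x_l))\in\omega_l+\mathbb Z$, with $\omega_1,\dots,\omega_d$ independent and uniform on $[0,1]$. In round $j$, each cell $Q\in\mathcal Q_j$ is treated as follows, with fresh randomness.
\begin{enumerate}
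\item Lay down a uniformly shifted grid of cubes with side $s_0$. A cube with centre $y$ is \emph{inner} if $B(y,2\rho)\subset Q$.
\item Attach to each inner cube estimates $\hat G(y),\hat H_1(y),\dots,\hat H_d(y)$, with accuracy $\tau/d$ in each coordinate, of the vectors
\begin{gather*}
G^f(y)=-\frac1\rho\int f(y+\rho z)\nabla\kappa(z)\,dz,\qquad H^f_l(y)=-\frac1\rho\int f(y+\rho z)\nabla\big(z_l\kappa(z)\big)dz .
\end{gather*}
\item Draw \emph{probes} $y_0,\dots,y_{M^2}$ independently and uniformly from the centres of inner cubes. The \emph{vectors of} $y$ are $\hat G(y)-\hat G(y_0),\hat H_1(y),\dots,\hat H_d(y)$. Let $\xi$ be the longest vector of any probe. An inner cube is a \emph{record} if one of its vectors is strictly longer than $\xi$.
\item Split $Q$ by the hyperplane $\xi\cdot z=\omega$, with $\omega$ uniform on $\{\xi\cdot z:z\in Q\}$. If $\xi=0$, use a coordinate direction instead.
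\end{enumerate}
The experimenter constructs only the cells containing one point $X$, and computes only the estimates for their probes and for the cube of $X$. This takes at most $\Lambda^{C'}\tau^{-2}$ units, and so does a local test.

The procedure $\textsc{Test}(\eps)$ runs the following independent trials for each level $\tau$ and each $j\in\{0,\dots,N-1\}$. Every trial starts by drawing $X$ uniformly from $\Omega$ and following it to its cell in a fresh copy of $\mathcal Q_j$.
\begin{enumerate}[(a)]
\item Run $M^{43}\tau^2/\eps^2$ \emph{local trials}. Each applies the local test at $X$.
\item For each $\eps'\in\{2\eps,4\eps,\dots\}$ with $\eps'\le\min\{1,M\tau\}$, run $M(\eps'/\eps)^2$ \emph{recursive trials}. If the cube of $X$ is a record in round $j$, identify this cube affinely with $\Omega$, run $\textsc{Test}(\eps')$ on it $\Lambda^2$ times, and reject if most runs reject.
\end{enumerate}
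$\textsc{Test}(\eps)$ rejects if any trial rejects. The recursion ends because there are no recursive trials when $\eps>1/2$.

\begin{theorem}\label{thm:main}
Let Assumption \ref{A1} hold. For all $d\ge1$, $\eps\in(0,1]$ and $\alpha\in(0,1/4]$, a majority vote over truncated runs of $\textsc{Test}(\eps)$ uses at most
\begin{gather*}
n=\big(2d\log(e/\eps)\big)^C\,\eps^{-2}\log(1/\alpha)
\end{gather*}
units. It rejects with probability at most $\alpha$ if $f$ is convex, and with probability at least $1-\alpha$ if $\Delta(f)\ge\eps$.
\end{theorem}

\begin{remark}
The size bound holds at every convex $f$. It does not depend on the cuts being well chosen, because the procedure rejects only on inequalities implied by convexity. The cuts matter for power alone.
\end{remark}

\section{Lower bounds}\label{lower}

\begin{theorem}\label{thm:lower}
Consider a test of \eqref{hyp} that uses at most $n$ units and has both error probabilities at most $1/4$ under Assumption \ref{A1}.
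\begin{enumerate}[(a)]
\item For all small $\eps$, we have $n\ge\eps^{-2}/C$.
\item Let $d\ge2$ and $\gamma=\min\{1,(d-1)/4\}$. If $(X_1,\dots,X_n)$ is drawn, from any joint distribution, before any outcome is seen, then there is $c_d>0$ such that, for all $\eps<c_d$,
\begin{gather*}
n\ge c_d\,\eps^{-2-\gamma}\big(\log(1/\eps)\big)^{-\gamma/2}.
\end{gather*}
\end{enumerate}
\end{theorem}

By Theorems \ref{thm:main} and \ref{thm:lower}(a), the smallest distance detectable with $n$ units lies between $n^{-1/2}/C$ and $(d\log n)^Cn^{-1/2}$ for large $n$. In particular it is $n^{-1/2+o(1)}$ whenever $d=n^{o(1)}$.

\begin{remark}
The functions used for part (b) have bounded second derivatives. Designs drawn in advance fail because they do not know the flat direction, and assuming this much smoothness would not help them.
\end{remark}

\section{Conclusion}

In a sequential experiment, the curvature of an arbitrary mean response can be tested at the parametric rate up to logarithms, with polynomial dependence on the number of treatments. The result is theoretical. The exponent $C$ produced by our proof is large, and we do not propose the stated tuning constants for applications. The best power of $d$, the need for logarithms and the smallest number of assignment waves remain open.

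\newpage
\section*{Appendix}
\appendix
\section{Proofs}

Let $\Pd$ be the class of compactly supported probability measures $\pi$ that are \emph{$1/d$-concave}:
\begin{gather}\label{BM}
\pi\big((1-t)A+tA'\big)^{1/d}\ge(1-t)\pi(A)^{1/d}+t\,\pi(A')^{1/d}
\end{gather}
for $t\in(0,1)$ and compact $A,A'$ of positive measure. We write $L$ for the relative interior of the support. By \citet{borell}, $\pi\in\Pd$ if and only if $L$ is convex of dimension $m\le d$ and $\pi$ is a point mass or has a density on $L$ whose $1/(d-m)$-th power is concave (a constant density if $m=d$). Such a measure is log-concave and is a projection of the uniform law on a convex body in $\R^d$. The class is closed under projections and under conditioning on convex sets.

We work in the affine hull of $L$, where $\kappa$ is defined with the same radii and \eqref{kernel} still holds. In the lemmas, norms and integrals refer to $\pi$ unless stated otherwise. A function $q\in L^1(\pi)$ is \emph{polar} if $\int qw\,d\pi\le0$ for every Lipschitz convex $w$. For bounded $q$ this extends to all convex $w\in L^1(\pi)$ by approximation from below. A Borel function $c\ge0$ is an \emph{$R$-majorant} of $u$ if $V_u(a,x,b)\le c[a,x,b]$ for all triples whose $R$-extension lies in $L$. This property passes to convex subsets of $L$.

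We use the theorem of \citet{strassen}: if compactly supported laws satisfy $\int w\,d\mu\le\int w\,d\mu'$ for all Lipschitz convex $w$, there are $X\sim\mu$ and $Y\sim\mu'$ with $\E[Y|X]=X$. We also use the following facts about absolutely continuous laws $\eta,\mu,\nu$ with finite second moments, which we identify with their densities.
\begin{enumerate}[(T1)]
\item The maximum $\mathcal T(\eta,\mu)$ of $\E[\xi\cdot X]$ over couplings of $\eta$ and $\mu$ is attained by $X=S_\mu(\xi)$, where $S_\mu=\nabla\psi_\mu$ is the unique gradient of a convex function that maps $\eta$ to $\mu$. Its almost everywhere Hessian satisfies $\eta=\mu(S_\mu)\det\nabla^2\psi_\mu$, $\eta$-a.e. If $\eta_t$ is the image of $\eta$ under the flow of a smooth compactly supported field $\zeta$, then $\frac d{dt}\mathcal T(\eta_t,\mu)|_{t=0}=\int\zeta\cdot S_\mu\,d\eta$ \citep[Theorems 2.12, 4.8 and 8.13]{villani}.
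\item If $e^{|x|^2/2}\nu(x)$ is log-concave, then $\int|S_\mu-S_\nu|^2d\eta\le2\KL(\mu|\nu)$. This follows from convexity of relative entropy along generalised geodesics \citep[Propositions 9.3.2 and 9.3.9]{ags}; see also \citet{kol} and \citet[Lemma 2.2]{gmw}.
\end{enumerate}

\subsection{Useful lemmas}

\begin{lemma}\label{lem:basic}
Let $X\sim\pi\in\Pd$ and let $w\in L^1(\pi)$ be convex on $L$.
\begin{enumerate}[(a)]
\item For $z\in\bar L$ and $\theta\in(0,1)$, the law of $(1-\theta)X+\theta z$ is at most $(1-\theta)^{-d}\pi$. For $\theta\le1/(2d)$ this is at most $(1+2d\theta)\pi$.
\item $w\ge-8d\|w\|_1$ on $L$.
\item In John coordinates, $\pi(|\nabla w|>\lambda)\le2d\theta+6d\|w\|_1/(\theta\lambda)$ for $0<\theta\le1/(2d)$ and $\lambda>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the form of the density. For (b), integrate $w((1-\theta)X+\theta z)\le(1-\theta)w(X)+\theta w(z)$ with $\theta=1/(d+1)$ to get $\theta w(z)\ge-(e+1)\|w\|_1$. For (c), let $X'=(1-\theta)X$ and let $v_l$ be the coordinate vectors. Convexity gives $\theta|\partial_lw(X')|\le\max_\pm w(X'\pm\theta v_l)-w(X')$, so $\E|\nabla w(X')|\le6d\|w\|_1/\theta$ by (a). Also by (a), the laws of $X'$ and $X$ differ by at most $2d\theta$ on any set.
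\end{proof}

Conditioning on the faces of a convex function was studied by \citet{cd}. We need the conditional laws to inherit concavity, as they do in the localisation methods of \citet{ls} and \citet{ciosmak}.

\begin{lemma}\label{lem:faces}
Let $\pi\in\Pd$, let $v$ be finite and convex on $L$, and let $\pi_\xi$ be the conditional law of $X\sim\pi$ given $\nabla v(X)=\xi$. For almost every $\xi$, $\pi_\xi\in\Pd$ and $v$ is affine on the relative interior $L_\xi\subset L$ of its support. If $q$ is polar, $qv\in L^1(\pi)$ and $\int qv\,d\pi=0$, then $q$ is polar for almost every $\pi_\xi$.
\end{lemma}

\begin{proof}
Write $D(y,x)=v(y)-v(x)-\nabla v(x)\cdot(y-x)\ge0$. For the first claim we may assume that $\pi$ is uniform on an open convex $L\subset\R^d$; the general case follows by projecting.

Let $A,A'\subset L$ be finite unions of closed rational boxes, let $t\in(0,1)$ and $a,a'>0$ be rational, and put $A''=(1-t)A+tA'$ and $a''=((1-t)a^{1/d}+ta'^{1/d})^d$. Suppose that
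\begin{gather*}
\mathcal E=\{\xi:\ \pi_\xi(A)\ge a,\ \pi_\xi(A')\ge a',\ \pi_\xi(A'')<a''\}
\end{gather*}
has probability $\delta>0$. Let $\mu$ and $\mu'$ be the averages of $\pi_\xi(\cdot|A)$ and $\pi_\xi(\cdot|A')$ over $\xi\in\mathcal E$. Then $\mu\le\pi/(\delta a)$ and $\mu'\le\pi/(\delta a')$, and these laws have a coupling with $D=0$.

For $s>0$ put $v_s=v+s|x|^2/2$, whose conjugate $v_s^*$ has a Lipschitz gradient. Take $X\sim\mu$. The law $\eta$ of $\Xi=\nabla v_s(X)$ is absolutely continuous, since $X=\nabla v_s^*(\Xi)$. Let $Y=\nabla\psi_{\mu'}(\Xi)$. By (T1), $(X,Y)$ minimises $\E[D(Y,X)+s|Y-X|^2/2]$ among couplings of $\mu$ and $\mu'$. Hence $\E D(Y,X)=O(s)$.

The point $W=(1-t)X+tY$ equals $\nabla\psi(\Xi)$ with $\psi=(1-t)v_s^*+t\psi_{\mu'}$. The Jacobian equations and concavity of $\det^{1/d}$ give $\det\nabla^2\psi\ge\delta a''|L|\eta$. By the area formula, $\int_{\{\nabla\psi\in U\}}\det\nabla^2\psi\le|U|$ for Borel $U$. So the law of $W$ is at most $\pi/(\delta a'')$.

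Take a weak limit of $(X,Y,W)$ as $s\to0$. The bound on the law of $W$ persists. Before the limit, $0\le(1-t)v(X)+tv(Y)-v(W)\le D(Y,X)$, so in the limit $v$ is affine on $[X,Y]$. As $v$ is almost surely differentiable at $X$ and $W$, we get $\nabla v(W)=\nabla v(X)\in\mathcal E$. Since $W\in A''$, this gives $\pi(A''\cap\{\nabla v\in\mathcal E\})\ge\delta a''$, contradicting the definition of $\mathcal E$.

Thus almost every $\pi_\xi$ satisfies \eqref{BM} for this countable family, and by approximation for all compact sets and all $t$. It is concentrated on $\{x\in L:\xi\in\partial v(x)\}$, which is convex and closed in $L$, and on which $v$ is affine. This set contains $L_\xi$.

For the last claim, assume $q\ne0$ and let $(X,Y)$ be a Strassen coupling of the normalised measures $q_+\pi$ and $q_-\pi$. Then $\E D(Y,X)=\E v(Y)-\E v(X)=0$, so $\nabla v(Y)=\nabla v(X)$ almost surely. Jensen's inequality given $X$ shows that $\int_{\{\nabla v\in\mathcal E\}}qw\,d\pi\le0$ for every Borel $\mathcal E$ and Lipschitz convex $w$. A countable dense family of such $w$ completes the proof.
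\end{proof}

The next proof adapts the moment measures of \citet{cek}, in the variational form of \citet{sant}, to a pair of laws. The integration by parts follows the idea of \citet{fathi}, and the bound on $\nabla S_\nu$ is due to \citet{kol}. For a symmetric matrix $H$, $|H_-|$ is the Frobenius norm of its negative part.

\begin{lemma}\label{lem:hess}
Let $\pi$ have a log-concave density on an open convex set $L\subset d\B\subset\R^m$, and let $u$ be $C^2$ near $\bar L$. Then
\begin{gather*}
\inf_{w\text{ convex}}\|u-w\|_1\le Cd^2\,\big\|\,|(\nabla^2u)_-|\,\big\|_2 .
\end{gather*}
\end{lemma}

\begin{proof}
Rescale so that $L\subset\B$, which accounts for the factor $d^2$. Replace $\pi$ by $\nu\propto e^{-|x|^2/2}\pi$, which changes both sides by bounded factors. Let $\delta$ be the left side under $\nu$. By the Hahn--Banach theorem there is a polar $q$ with $|q|\le1$ and $\int qu\,d\nu=\delta$. For $0<s<1/2$ put $\mu=(1-sq)\nu$, so that $\KL(\mu|\nu)\le s^2$.

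Appending a Strassen coupling of $\nu$ and $\mu$ to an optimal coupling of $\eta$ and $\nu$ shows that
\begin{gather*}
0\le\mathcal G(\eta)\equiv\mathcal T(\eta,\mu)-\mathcal T(\eta,\nu)\le2\int|\xi|\,d\eta .
\end{gather*}
Let $\gamma_\varsigma=N(0,\varsigma^{-1}I)$ and let $\eta$ minimise $\mathcal G(\eta)+\KL(\eta|\gamma_\varsigma)$. A minimiser exists because $\mathcal G$ is Lipschitz for the $1$-Wasserstein distance, in which the sublevel sets of $\KL(\cdot|\gamma_\varsigma)$ are compact. Comparison with $\gamma_\varsigma$ gives $\KL(\eta|\gamma_\varsigma)\le2\sqrt{m/\varsigma}$, and the entropy inequality gives $\frac\varsigma4\int|\xi|^2d\eta\le\KL(\eta|\gamma_\varsigma)+m$. We can therefore fix $\varsigma$ so small that $\varsigma\|\xi\|_{L^2(\eta)}\le s^2$.

Take $\psi_\mu$ and $\psi_\nu$ to be $1$-Lipschitz on $\R^m$, and put $U=\psi_\mu-\psi_\nu+\varsigma|\xi|^2/2$. By (T1), varying $\eta$ along flows gives $\int\operatorname{div}\zeta\,d\eta=\int\zeta\cdot\nabla U\,d\eta$. Thus $\nabla\eta=-\eta\nabla U$ weakly, and $\eta\propto e^{-U}$. By (T2),
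\begin{gather*}
\|S_\mu-S_\nu\|_{L^2(\eta)}\le\sqrt2\,s,\qquad\text{so}\qquad\|\nabla U\|_{L^2(\eta)}\le2s .
\end{gather*}

The map $S_\nu(\cdot+h)$ is also the gradient of a convex function. Put $U_h=U(\cdot+h)-U$ and note that $\int e^{-U_h}d\eta=1$. By (T2) and the data processing inequality,
\begin{gather*}
\int|S_\nu(\cdot+h)-S_\nu|^2d\eta\le2\KL\big(\eta(\cdot-h)\,|\,\eta\big)=2\int\big(e^{-U_h}-1+U_h\big)d\eta .
\end{gather*}
Divide by $|h|^2$ and let $h\to0$ along each axis. Dominated convergence applies because $|U_h|\le|h|(2+\varsigma|\xi|+\varsigma|h|)$ and $\eta$ has Gaussian tails. We obtain $S_\nu\in W^{1,2}_{loc}$ and $\int|\nabla S_\nu|^2d\eta\le\int|\nabla U|^2d\eta\le4s^2$.

Finally, a Taylor expansion and an integration by parts give
\begin{align*}
-s\delta=\int\big(u(S_\mu)-u(S_\nu)\big)d\eta&=\int\nabla u(S_\nu)\cdot\nabla U\,d\eta+O(s^2)\\
&=\int\operatorname{tr}\big(\nabla^2u(S_\nu)\nabla S_\nu\big)d\eta+O(s^2).
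\end{align*}
Since $\nabla S_\nu$ is positive semidefinite, the last integral is at least $-2s\|\,|(\nabla^2u)_-|\,\|_{L^2(\nu)}$. Divide by $s$ and let $s\to0$.
\end{proof}

\begin{lemma}\label{lem:bulk}
Let $\pi\in\Pd$, let $c$ be an $R$-majorant of $u\in L^2(\pi)$, and let $\beta\in(0,1)$. Then
\begin{gather*}
\inf_{w\text{ convex}}\|u-w\|_1\le\beta\|u\|_2+(2dR/\beta)^C\|c\|_2 .
\end{gather*}
\end{lemma}

\begin{proof}
Point masses are trivial. Otherwise use John coordinates. Let $\theta_1\le1/(8dR)$ and $\theta=\theta_1^2$, and put $\tilde u(x)=\K_{\theta/2}u((1-\theta)x)$. This function is smooth near $\bar L$, and $\|\tilde u\|_2\le2\|u\|_2$ by Lemma \ref{lem:basic}(a).

We first compare $\tilde u$ with $u$. Let $L_1=(1-2R\theta_1)L$, so that $\pi(L\setminus L_1)\le2dR\theta_1$. For $x\in L_1$ and $|z|\le1/2$, write $x_t=x+t(z-x)$. The $R$-extension of the triple $(x,x_\theta,x_{\theta_1})$ lies in $L$, so
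\begin{gather*}
u(x_\theta)-u(x)\le\theta_1\big(u(x_{\theta_1})-u(x)\big)+c[x,x_\theta,x_{\theta_1}].
\end{gather*}
Average over $z=Z/2$ and integrate over $L_1$, using Lemma \ref{lem:basic}(a). On $L\setminus L_1$ use the Cauchy--Schwarz inequality. This gives $\|(\tilde u-u)_+\|_1\le C\sqrt{dR\theta_1}\|u\|_2+C\|c\|_2$. For each $z$, the density $h$ of $X_\theta$ with respect to $\pi$ is at most $1+2d\theta$, so $\|h-1\|_2^2\le2d\theta$. Hence $|\int(\tilde u-u)|\le\sqrt{2d\theta}\|u\|_2$, and
\begin{gather}\label{close}
\|\tilde u-u\|_1\le C\sqrt{dR\theta_1}\,\|u\|_2+C\|c\|_2 .
\end{gather}

Next let $r\le\theta/(8dR)$, let $x'=(1-\theta)x$ with $x\in L$, and let $v$ be a unit vector. For $y\in B(x',\theta/2)$, the $R$-extension of $(y-rv,y,y+rv)$ lies in $L$. Averaging over $y$ and using \eqref{kernel}, the second difference of $\K_{\theta/2}u$ at $x'$ with step $rv$ is at least $-C\A_{\theta/2}c(x')$. By Taylor's theorem and \eqref{kernel},
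\begin{gather*}
\partial_v^2\K_{\theta/2}u(x')\ge-Cr^{-2}\A_{\theta/2}c(x')-Cr(d/\theta)^3\A_{\theta/2}|u|(x').
\end{gather*}
The right side does not depend on $v$. By Lemma \ref{lem:basic}(a),
\begin{gather*}
\big\|\,|(\nabla^2\tilde u)_-|\,\big\|_2\le C\sqrt d\,\big(r^{-2}\|c\|_2+r(d/\theta)^3\|u\|_2\big).
\end{gather*}
Apply Lemma \ref{lem:hess} to $\tilde u$ and add \eqref{close}, with $\theta_1=\beta^2/(CdR)$ and $r=\beta\theta^3/(Cd^6R)$.
\end{proof}

Lemma \ref{lem:bulk} says little when the violation lives on a set of small measure. The next lemma removes this weakness by passing to a convex piece on which the violation is dense. Its first step is a multivariate relative of the shadow construction of \citet{bj}, and its second is a Calder\'on--Zygmund stopping argument.

\begin{lemma}\label{lem:CZ}
Let $\pi\in\Pd$, let $g\neq0$ be bounded and polar, and let $c$ be an $R$-majorant of $g$. With $\ell=1+\log(\|g\|_\infty/\|g\|_2)$,
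\begin{gather*}
\|g\|_2\le(2dR\ell)^C\|c\|_2 .
\end{gather*}
\end{lemma}

\begin{proof}
Normalise $\|g\|_2=1$ and put $B=512d\ell$. Suppose that $\|c\|_2\le\iota=(dRB)^{-C}$ with $C$ large. We will show that
\begin{gather}\label{tails}
\pi(g>\tau)\le(B\tau)^{-2}\ \text{ for }\tau>0,\qquad\pi(g<-\tau)\le(B\tau)^{-2}\ \text{ for }\tau\ge1/2 .
\end{gather}
Integrating these tails gives $\|g\|_2^2\le1/4+4\ell/B^2<1$, a contradiction.

\medskip\noindent\textbf{Step 1: upper tail.} Suppose that the first bound fails at $\tau$. Divide $g$ and $c$ by $\tau$, and put $A=\{g>1\}$ and $\delta=\pi(A)$. Then
\begin{gather}\label{energy}
\int(g^2+c^2/\iota^2)\,d\pi\le2B^2\delta .
\end{gather}
Let $G=\{g\le1/2\}$, $b=(1+2g_-)\one_G$ and $w_0=\varsigma|x|^2$, with $\varsigma>0$ so small that $\int bw_0\le\delta/4$. Over convex $v\in L^1(\pi)$, minimise
\begin{gather*}
J(v)=\int b\,(v-w_0)_+\,d\pi+\int_A(1-v)_+\,d\pi .
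\end{gather*}
Replacing $v$ by $v_+$ does not increase $J$. For $v\ge0$, polarity gives $\int g_-v\ge\int g_+v\ge\int_Av$, and so
\begin{gather*}
J(v)\ge\frac{3\delta}4+\int bv-\int_Av\ge\frac{3\delta}4+\int_Gv+\int g_+v\ge\frac{3\delta}4+\frac{\|v\|_1}2 .
\end{gather*}
Since $J(0)=\delta$, we may restrict to $v\ge0$ with $\|v\|_1\le\delta/2$. These functions are compact for locally uniform convergence on $L$, so Fatou's lemma gives a minimiser $v$ among them. It satisfies $\pi(v\ge1)\le\delta/2$.

The functional $J$ is convex and continuous on $L^1(\pi)$. By the first-order condition on the cone of convex functions, it has a subgradient $-q$ at $v$ such that $q$ is polar and $\int qv=0$. Subgradients of $J$ are computed pointwise:
\begin{itemize}
\item on $A$, $0\le q\le1$, with $q=1$ where $v<1$;
\item on $G$, $-b\le q\le0$, with $q=-b$ where $v>w_0$ and $q=0$ where $v<w_0$;
\item elsewhere, $q=0$.
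\end{itemize}
In particular $\int q_+\ge\delta/2$. Apply Lemma \ref{lem:faces} to $v$ and $q$. By \eqref{energy}, we can choose $\xi$ for which these relations and the conclusions of that lemma hold, and
\begin{gather*}
a\equiv\int q_+d\pi_\xi>0,\qquad\int(g^2+c^2/\iota^2)\,d\pi_\xi\le5B^2a .
\end{gather*}

As $\int q\,d\pi_\xi=0$, the measure $\pi_\xi$ is not a point mass. Since $v$ is affine on $L_\xi$, the set $\{v=w_0\}$ is $\pi_\xi$-null and $L'=L_\xi\cap\{v>w_0\}$ is convex. Thus $q_-=b\one_{L'}$, $\pi_\xi$-a.e. Testing polarity with $\dist(\cdot,L')$ shows that $q_+$ also vanishes outside $L'$. Therefore
\begin{gather*}
a\le\pi_\xi(L')\le\int q_-d\pi_\xi+\pi_\xi(g>1/2)\le21B^2a .
\end{gather*}
For the rest of this step we work under $\pi'=\pi_\xi(\cdot|L')\in\Pd$. Under this measure $q$ is polar and
\begin{gather*}
\int q_+=\int q_-\ge\frac1{21B^2},\qquad\|g\|_2\le3B,\qquad\|q\|_2\le7B,\qquad\|c\|_2\le3B\iota .
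\end{gather*}

Let $\beta$ be a large fixed power of $1/(dB)$. By Lemma \ref{lem:bulk} and the choice of $\iota$, some convex $w$ has $\|g-w\|_1\le\beta$. So $|g-w|\le0.1$ outside a set $\mathcal E$ with $\pi'(\mathcal E)\le10\beta$, and $\int_{\mathcal E}q_-\le7B\sqrt{10\beta}<\int q_-$. Outside $\mathcal E$, $q_->0$ implies $w\le0.6$. Hence the convex set $\{w\le0.6\}$ is nonempty. Let $h$ be the distance to it in John coordinates for $L'$, so that $h\le2d$. Then
\begin{gather*}
\int q_-h\le14dB\sqrt{10\beta}.
\end{gather*}
Outside $\mathcal E$, $q_+>0$ implies $w\ge0.9$, and then $h\ge0.3/|\nabla w|$ by convexity. Lemma \ref{lem:basic}(c) with $\theta=1/(200dB^2)$ and $\lambda=Cd^2B^5$ gives $\pi'(|\nabla w|>\lambda)\le1/(50B^2)$. Thus
\begin{gather*}
\int q_+h\ge\frac{0.3}\lambda\Big(\frac1{21B^2}-\frac1{50B^2}-10\beta\Big).
\end{gather*}
For our choice of $\beta$ the last two displays give $\int qh>0$, contradicting polarity.

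\medskip\noindent\textbf{Step 2: lower tail.} Return to $\pi$ and $\|g\|_2=1$. Since $\int g=0$, Step 1 gives $\|g\|_1=2\int g_+\le4/B$. Suppose that the second bound in \eqref{tails} fails at $\tau\ge1/2$. Divide $g$ and $c$ by $\tau$, and now put $A=\{g<-1\}$ and $\delta=\pi(A)$. Then \eqref{energy} holds and $\|g\|_1\le1/(64d)$.

Bisect $L$ repeatedly into halves of equal measure, cycling through the coordinate directions. By Lemma \ref{lem:basic}(a), each bisection multiplies the range of the coordinate used by at most $1-1/(2d)$. So the diameters tend to zero. Stop at a piece when the average of $|g|$ on it first exceeds $1/(64d)$; this average is then at most $1/(32d)$. By martingale convergence, the stopped pieces cover $A$ up to a null set. By \eqref{energy}, the conditional law $\pi'$ on one of them satisfies
\begin{gather*}
(64d)^{-2}\le\int(g^2+c^2/\iota^2)\,d\pi'\le2B^2\pi'(A).
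\end{gather*}
Lemma \ref{lem:bulk} gives a convex $w$ with $\|g-w\|_{L^1(\pi')}\le\beta=(200dB)^{-2}$. Then $\|w\|_{L^1(\pi')}\le1/(16d)$, so $w\ge-1/2$ by Lemma \ref{lem:basic}(b). It follows that $\pi'(A)\le2\beta$, which contradicts the last display.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We show that $\textsc{Test}(\eps)$ has both error probabilities at most $1/10$ and, for every $f$, uses at most $\Lambda^{C'}\eps^{-2}$ units in expectation. Truncating each run at ten times this bound raises the error probabilities to at most $1/5$. A majority vote over $C\log(1/\alpha)$ runs then proves the theorem. We argue by induction on $\lfloor\log_2(1/\eps)\rfloor$, so the claim is available for all $\eps'\ge2\eps$. In particular, the vote inside a recursive trial errs with probability at most $p$.

Put $R_0=40dP$ and $R=1+dR_0P/s_0$. When $\Delta(f)\ge\eps$, the factor in Proposition \ref{prop} is at most $\Gamma=\Lambda^C$, with $C$ independent of $C_1$. We choose $C_1$ so that $M^{1/4}\ge16\Gamma\Lambda N$ and $M\ge CdP^2$.

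\medskip\noindent\textbf{Step 1: size and sample size.} There are at most $\Lambda^{C'}\eps^{-2}$ trials. If $f$ is convex, each rejects with probability at most $(d^2+2)p$. So the size is at most $1/10$ for large $C_0$.

Fix a cell, its grid, all its estimates and $y_0$. A uniformly drawn inner cube is exchangeable with $y_1,\dots,y_{M^2}$. Hence, for every $f$,
\begin{gather}\label{record}
\Pr(\text{the cube of $X$ is a record in round }j)\le M^{-2}.
\end{gather}
Apart from recursive calls, the trials use at most $\Lambda^{C'}\eps^{-2}$ units, because each uses $\Lambda^{C'}\tau^{-2}$ and $\eps'\le M\tau$. Suppose that $\textsc{Test}(\eps')$ uses at most $n_0/\eps'^2$ units in expectation for all $\eps'\ge2\eps$. There are at most $\Lambda^2N$ choices of $(\tau,j,\eps')$, so by \eqref{record} the calls use in expectation at most
\begin{gather*}
\Lambda^2N\cdot\frac{M\eps'^2}{\eps^2}\cdot\frac1{M^2}\cdot\frac{\Lambda^2n_0}{\eps'^2}\le\frac{n_0}{2\eps^2}
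\end{gather*}
units. As $\Lambda$ is nonincreasing in $\eps$, the induction closes with $n_0=2\Lambda^{C'}$.

\medskip\noindent\textbf{Step 2: a candidate majorant.} From now on $\Delta=\Delta(f)\ge\eps$. Fix a level $\tau$ and a round $j$. For $z\in\Omega$ let $Q\in\mathcal Q_j$ be its cell and $Q'$ its cube. Define the following random sets, where a condition involving a ball applies only if $B(z,\rho)\subset Q$, and one involving $Q'$ only if $Q'$ is inner:
\begin{align*}
\mathcal B&=\big\{z:\ \max\{|g(z)|,\ \avg_Q|g|,\ \A_\rho|g|(z),\ (\avg_{Q'}g^2)^{1/2}\}>M\tau\big\},\\
\mathcal B'&=\{z:\ \A_\sigma|g|(z)>M^8\tau\},\\
\mathcal W&=\{z:\ \min\{T_1(z),T_2(z),T_3(z)\}\le-\tau/16\}.
\end{align*}
Each of these averaging operations is a contraction in $L^2$ within a cell. So, for every realisation,
\begin{gather}\label{bad}
|\mathcal B|\le4\Delta^2/(M\tau)^2,\qquad|\mathcal B'|\le\Delta^2/(M^8\tau)^2 .
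\end{gather}
Let $\phi_{Q'}$ be the convex projection of $f$ on $Q'$ and $\Delta_{Q'}^2=\avg_{Q'}(f-\phi_{Q'})^2$. Let $\mathcal R=|f-\phi_{Q'}|$ on record cubes with $\Delta_{Q'}\le M\tau$, and $\mathcal R=0$ elsewhere. Let $\Omega_r$ be the set of points within $r=\tau_0^2/(2d)$ of $\partial\Omega$, so that $|\Omega_r|\le\tau_0^2$. Put
\begin{gather*}
\chi_{\tau,j}=2\tau\big(\one_{\mathcal B}+M^7\one_{\mathcal B'}+M^{21}\one_{\mathcal W}\big)+\mathcal R,\qquad c=\tau_0+2\cdot\one_{\Omega_r}+2\sum_{\tau,j}\E\chi_{\tau,j}.
\end{gather*}

We claim that $c$ satisfies the condition of Proposition \ref{prop}. Fix a triple as in that proposition and put $V=V_f(a,x,b)\le2$. We may assume that $V\ge\tau_0$ and $x\notin\Omega_r$. Let $\tau$ be the level with $\tau\le V<2\tau$. It suffices to show that
\begin{gather}\label{goal}
\Pr\big(\chi_{\tau,j}[a,x,b]\ge V\text{ for some }j<N\big)\ge1/2 .
\end{gather}

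\medskip\noindent\textbf{Step 3: the cuts preserve the triple.} The set
\begin{gather*}
S=\{h:\ x\pm h\in\Omega,\ \phi(x+h)+\phi(x-h)-2\phi(x)\le\tau\}
\end{gather*}
is symmetric and convex, and it contains $(R-1)(b-a)$. Since $|\phi|\le8d$, it also contains a cube of side $\tau r/(16d)$ in the original coordinates. Call the cell $Q$ of $x$ \emph{roomy} if
\begin{gather}\label{roomy}
x+(Q-Q)/P\subset Q\qquad\text{and}\qquad x+S/R_0\subset Q .
\end{gather}
In a roomy cell we have $B(x,4\rho)\subset Q$, $|h|\le dR_0$ for $h\in S$, and $|b-a|\le s_0/P$.

For the initial cell, both sets on the left of \eqref{roomy} lie in the box centred at $x$ with half-sides $3x_l(1-x_l)/P$. On the logit scale its sides have length at most $12/P$. So the initial cell is roomy except with probability $12d/P$.

Suppose that the cell $Q\in\mathcal Q_j$ of $x$ is roomy. Let $Q'$ be the cube of $x$, which is inner, and let $y$ be its centre. Call the round \emph{regular} if:
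\begin{enumerate}[(i)]
\item $x$ is further than $s_0/P$ from $\partial Q'$, so that $[a,b]\subset Q'$;
\item the estimates at $y$ and at the probes achieve their accuracy;
\item the cube of each probe contains a point where $\A_\rho|g|\le4M^2P\avg_Q|g|$.
\end{enumerate}
Conditions (i) and (ii) fail with probabilities at most $2d/P$ and $1/P$. The inner cubes cover $(1-3\rho)Q$, which is at least half of $Q$. By Markov's inequality, (iii) fails with probability at most $(M^2+1)/(2M^2P)\le1/P$.

We \emph{stop} in round $j$ if one of the following holds:
\begin{enumerate}[(A)]
\item one of $a,x,b$ lies in $\mathcal B$;
\item (A) fails and $Q'$ is a record;
\item (A) and (B) fail and $|\xi|\le M^5\tau$.
\end{enumerate}

Consider a regular round in which (A) and (B) fail. Integration by parts gives $G^\phi(z)=\E\nabla\phi(z+\rho Z)$ and $H_l^\phi(z)=\E[Z_l\nabla\phi(z+\rho Z)]$. As in \eqref{kernel}, $|G^g|$ and $|H_l^g|$ at the centre of an inner cube are at most $C(d/\rho)\A_\rho|g|$ evaluated at any point of that cube. So at $y$ and at the probes, the estimates are within $M^4\tau$ of $G^\phi$ and $H_l^\phi$. Put $t=|\xi|+2M^4\tau$. Since $Q'$ is not a record,
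\begin{gather}\label{sizes}
|G^\phi(z)-G^\phi(y_0)|\le t,\qquad|H^\phi_l(z)|\le t\qquad\text{for }z\in\{y,y_0,\dots,y_{M^2}\}.
\end{gather}
For such $z$, let $\ell_z$ be the average of the tangent planes of $\phi$ at $z+\rho Z$, and put $D_z=\phi-\ell_z$. The function $D_z$ is convex and nonnegative, $\ell_z$ has slope $G^\phi(z)$, and
\begin{gather}\label{height}
\K_\rho D_z(z)=\K_\rho\phi(z)-\ell_z(z)=\rho\sum_l\big(H_l^\phi(z)\big)_l\le dt .
\end{gather}
For $z\in Q'$ the ball $B(z,\rho_1)$ lies in $B(y,(1-\frac1{2d})\rho)$, where the kernel is constant. Also $(\rho/\rho_1)^d\le4$. Hence
\begin{gather}\label{Dy}
D_y(z)\le\A_{\rho_1}D_y(z)\le4dt\qquad\text{for }z\in Q'.
\end{gather}
The affine function $\ell_y-\ell_{y_i}$ is at most $dt$ at $y_i$, by \eqref{height} and $\ell_y\le\K_\rho\phi$. Its slope is at most $2t$ by \eqref{sizes}, and $|x-y_i|\le2d$. Together with \eqref{Dy} this gives $D_{y_i}(x)\le9dt$.

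Now let $h\in S$ and $k=(\phi(x+h)-\phi(x-h))/2$. The tangent plane at any point $w$ lies below $\phi$ at $x\pm h$, so
\begin{gather*}
|\nabla\phi(w)\cdot h-k|\le\tau/2+\phi(x)-\phi(w)-\nabla\phi(w)\cdot(x-w).
\end{gather*}
Averaging over $w=y_i+\rho Z$ gives $\E|\nabla\phi(y_i+\rho Z)\cdot h-k|\le10dt$. The constant $k$ cancels in $G^\phi(y_i)-G^\phi(y_0)$, and it cancels in $H_l^\phi(y_i)$ because $\E Z=0$. Therefore
\begin{gather}\label{ortho}
|\xi\cdot h|\le20dt+2M^4\tau\,dR_0\qquad\text{for all }h\in S .
\end{gather}

Suppose that (C) also fails, so that $|\xi|>M^5\tau$ and $t\le2|\xi|$. The position of the cut is uniform on an interval of length at least $2|\xi|$. By \eqref{ortho}, the cut meets $x+S/R_0$ with probability at most $40d/R_0+2d/M\le2/P$. It meets $x+(Q-Q)/P$ with probability at most $2/P$. If it meets neither set, the next cell is roomy.

Summing over rounds, all cells are roomy and all rounds are regular up to the stop, except with probability $(12d+N(2d+6))/P\le1/5$.

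It remains to see that we stop. Any section of a convex body $Q$ has volume at most $d|Q|$ divided by the width of $Q$ in the normal direction. So, with probability at least $1/(3d)$, a cut leaves at most $2/3$ of the volume on each side. The cell of $x$ in $\mathcal Q_N$ thus has expected volume at most $e^{-N/(9d)}$. If that cell is roomy, its volume is at least $(\tau r/(16dR_0))^d\ge e^{-C'd\Lambda}$. By Markov's inequality this has probability at most $1/10$ for large $C_0$. Hence, with probability at least $7/10$, we stop in a regular round $j<N$ with a roomy cell.

\medskip\noindent\textbf{Step 4: proof of \eqref{goal}.} We show that $\chi_{\tau,j}[a,x,b]\ge V$ at such a stop. In case (A) this follows from $V<2\tau$. In case (B), $x\notin\mathcal B$ gives $\Delta_{Q'}\le M\tau$, and convexity of $\phi_{Q'}$ gives $V\le\mathcal R(a)+\mathcal R(x)+\mathcal R(b)$.

In case (C), we are done if one of $a,x,b$ lies in $\mathcal W$, or if $\mathcal B'$ contains at least a fraction $M^{-7}$ of $[a,b]$. Suppose that neither happens. For $z\in\{a,b\}$, \eqref{Dy} and the failure of (A) give
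\begin{gather*}
\K_{\rho_1}f(z)-f(z)\le\K_{\rho_1}D_y(z)+C\A_\rho|g|(x)+|g(z)|\le CdM^5\tau .
\end{gather*}
As $T_2(z)>-\tau/16$ and $\sigma=M^{-6}$, it follows that $\K_\sigma f(z)\le f(z)+\tau/8$. Also $\K_\sigma f(x)\ge f(x)-\tau/16$, because $T_1(x)>-\tau/16$. So $V_{\K_\sigma f}(a,x,b)\ge\tau/2$. The Green function of the second derivative on $[0,1]$ is at most $1/4$, and $|b-a|\le1$. Hence
\begin{gather}\label{T3}
\int_0^1T_3\big(a+s(b-a)\big)_-\,ds\ge2\tau .
\end{gather}
Every point of $[a,b]$ is within $M^{-7}\le\sigma/(4d)$ of a point of $[a,b]\setminus\mathcal B'$. Since $\K_\sigma\phi$ is convex, \eqref{kernel} gives $(T_3)_-\le C(d/\sigma)^2M^8\tau\le M^{21}\tau$ on the whole segment. By \eqref{T3}, $\mathcal W$ contains at least a fraction $M^{-21}$ of it. Thus $\chi_{\tau,j}[a,x,b]\ge2\tau$, and \eqref{goal} is proved.

\medskip\noindent\textbf{Step 5: power.} Proposition \ref{prop} now gives $\|c\|_2\ge\Delta/\Gamma$. By Jensen's inequality and \eqref{bad}, the terms of $c$ that come from $\tau_0$, $\Omega_r$, $\mathcal B$ and $\mathcal B'$ have total norm at most $15\Lambda N\Delta/M\le\Delta/(2\Gamma)$. Since $16\Gamma\Lambda N\le M^{1/4}$, there is a pair $(\tau,j)$ for which
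\begin{gather*}
M^{42}\tau^2\,\E|\mathcal W|\ge M^{-1/2}\eps^2\qquad\text{or}\qquad\E\|\mathcal R\|_2^2\ge M^{-1/2}\eps^2 .
\end{gather*}

In the first case, a local trial for $(\tau,j)$ has $X\in\mathcal W$ with probability $\E|\mathcal W|\ge4\eps^2/(M^{43}\tau^2)$, because $X$ is independent of the partitions. So at least one trial does, with probability at least $1-e^{-4}$. The first such trial rejects unless one of its estimates fails.

In the second case, with $Q'$ the cube of $X$,
\begin{gather*}
\E\big[\Delta_{Q'}^2\one\{Q'\text{ is a record},\ \Delta_{Q'}\le M\tau\}\big]\ge M^{-1/2}\eps^2 .
\end{gather*}
By \eqref{record}, cubes with $\Delta_{Q'}<2\eps$ contribute at most $4\eps^2/M^2$. Split the others into dyadic ranges, noting that $\Delta_{Q'}\le1$. For some $\eps'$ used in the recursive trials,
\begin{gather*}
\Pr(Q'\text{ is a record},\ \Delta_{Q'}\ge\eps')\ge\frac{\eps^2}{8\Lambda M^{1/2}\eps'^2}\ge\frac{4\eps^2}{M\eps'^2}.
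\end{gather*}
With probability at least $1-e^{-4}$, some recursive trial for $(\tau,j,\eps')$ finds such a cube. By the induction hypothesis, the first such trial rejects with probability at least $1-p$.

In both cases $\textsc{Test}(\eps)$ rejects with probability at least $9/10$. \qed

\section{Proof of Theorem \ref{thm:lower}}

Let the outcomes be $N(f(x),1/2)$, which satisfies Assumption \ref{A1} when $|f|\le1/2$.

For (a), compare $f=0$ with $f=C\eps x_1(1-x_1)$, which has $\Delta(f)\ge\eps$. Under any sequential design the Kullback--Leibler divergence between the laws of the data is at most $Cn\eps^2$. Pinsker's inequality gives the claim.

For (b), let $C_d$ denote constants depending on $d$. Let $(u,y)\in\R\times\R^{d-1}$ be orthonormal coordinates with origin at the centre of $\Omega$, rotated uniformly at random. Fix a smooth nonzero $\psi$ with values in $[0,1]$ and support in $(0,1)^{d-1}$. Put $\psi_k(y)=\psi(y/w-k)$ for $k\in\mathbb Z^{d-1}$. With independent standard normal $\zeta_k$ and $\zeta_k'$, define
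\begin{gather*}
f_0=\frac{|y|^2}d+a\sum_k\zeta_k\psi_k(y),\qquad f_1=\frac{|y|^2}d+a\sum_k(\zeta_k\cos u+\zeta_k'\sin u)\psi_k(y).
\end{gather*}
Take $w^2=C_da\sqrt{\log(1/a)}$ with a large constant, and let $a\to0$. With probability tending to one, all coefficients that matter on $\Omega$ are $O(\sqrt{\log(1/a)})$. On this event $f_0$ is convex and $|f_0|,|f_1|\le1/2$.

The cylinder $\{|u|\le1/4,\ |y|\le1/4\}$ lies in $\Omega$. Taking the even part in $u$ preserves convexity and contracts $L^2$ distances. For fixed $y$ in the support of $\psi_k$, the even part of $f_1$ is a constant plus $a\zeta_k\psi_k(y)\cos u$. Since $\cos$ is strictly concave on $[-1/4,1/4]$,
\begin{gather*}
\Delta(f_1)^2\ge\frac{a^2}C\sum_k(\zeta_k)_+^2\int_{|y|\le1/4}\psi_k^2\,dy .
\end{gather*}
By the law of large numbers, choosing $a=C_d\eps$ gives $\Delta(f_1)\ge\eps$ with probability tending to one. The laws of the data under the two priors must therefore be at total variation distance at least $1/2-o(1)$.

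The design is independent of the rotation and of the coefficients. Given the design and the rotation, the outcomes are Gaussian under both priors, with the same mean. Their covariance matrices satisfy $\Sigma_0,\Sigma_1\succeq I/2$ and
\begin{gather*}
(\Sigma_0-\Sigma_1)_{ii'}=a^2\big(1-\cos(u_i-u_{i'})\big)\sum_k\psi_k(y_i)\psi_k(y_{i'}).
\end{gather*}
Put $\lambda=|X_i-X_{i'}|\le\sqrt d$. This entry is at most $a^2\lambda^2$, and it vanishes unless $|y_i-y_{i'}|\le\sqrt d\,w$. Over the rotation, the latter event has probability at most $C_d\min\{1,(w/\lambda)^{d-1}\}\le C_d(w/\lambda)^{4\gamma}$. So each entry has mean square at most $C_da^4w^{4\gamma}$.

The Kullback--Leibler divergence between the two Gaussian laws is at most $2\sum_{i,i'}(\Sigma_0-\Sigma_1)_{ii'}^2$. By Pinsker's inequality, $n^2a^4w^{4\gamma}$ is bounded away from zero. Substituting $a$ and $w$ gives the result. \qed

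\end{document}
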